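\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Conclusion}
\numberwithin{equation}{section}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\hL}{\tfrac L2}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}
\title{Decay of Nonradial Perturbations of Relativistic Stars
in the Linearized Einstein--Euler System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that gravitational radiation damps the nonradial oscillations of
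almost every static polytropic star. Let $p=K\epsilon^\gamma$, where
$\frac43<\gamma<2$ lies outside a countable set. For all but countably many
central densities, every finite energy solution of the linearized
Einstein--Euler system composed of harmonics of degree $l\ge2$ converges
locally to a steady circulation. The limit is zero for irrotational data, and
the rest of the energy is radiated to infinity. The gravitational field need
not be weak, and the surface is a physical vacuum boundary. The main step
excludes oscillations that emit no waves. We continue such an oscillation
analytically, first to a Newtonian star and then to a homogeneous one, where it
contradicts a sign property of Jacobi polynomials. We also show that no star
admits a uniform decay rate faster than logarithmic.
\end{abstract}

\section{Introduction}

We study the long time behaviour of a slightly disturbed relativistic star.
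Metric and matter satisfy the Einstein--Euler system
\begin{equation}\label{EE}
 R_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}=2T_{\alpha\beta},\qquad
 T_{\alpha\beta}=(\epsilon+p)u_\alpha u_\beta+pg_{\alpha\beta},\qquad
 \nabla^\alpha T_{\alpha\beta}=0.
\end{equation}
Here $\epsilon$, $p$ and $u^\alpha$ are the energy density, pressure and
four-velocity. The speed of light and $4\pi$ times Newton's constant are set
equal to one. The guiding example of an equation of state is the polytropic law
\begin{equation}\label{poly}
 p=K\epsilon^\gamma,\qquad \gamma=1+\tfrac1n .
\end{equation}

For isolated bodies, the Cauchy problem for \eqref{EE}, \eqref{poly} was solved
locally in time by Rendall \cite{Ren} and, in greater generality, by Brauer and
Karp \cite{BK}. Both works require Makino's variable $\epsilon^{(\gamma-1)/2}$
to be continuously differentiable. At the surface of a static star this variable
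vanishes like the square root of the distance. The equilibria are therefore left
out, as is pointed out in \cite{BK}, and with them the question of what becomes
of a star after it has been disturbed. Since the work of Thorne and Campolattaro
\cite{TC}, the expected answer has been that its nonradial vibrations are
carried away by gravitational waves. We prove this for the linearized system and
almost every polytrope (Corollary \ref{cor:main}).

Let us recall what is known. Radial perturbations were analysed by Chandrasekhar
\cite{Cha}. There is now a rigorous spectral theory, due to Had\v zi\'c, Lin and
Rein \cite{HLR,HL} for gases; see Hao and Xu \cite{HX} for liquids. These
perturbations do not radiate. Newtonian barotropic stars are stable under
nonradial perturbations by the Antonov--Lebovitz theorem \cite{Leb,JM,LZ}, but
they oscillate for ever. For nonradial perturbations in general relativity there
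are the variational principle of Detweiler and Ipser \cite{DI}, Moncrief's gauge
invariant Hamiltonian \cite{Mon}, and stability criteria in terms of the
canonical energy \cite{GSW,PSW}. Kind, Ehlers and Schmidt \cite{KES} solved the
linear initial value problem when the surface density is positive. Damping rates
of individual modes have been computed numerically for many models. To our
knowledge, no theorem has shown that the coupled oscillations of the fluid and
the field decay.

Positivity of the energy does not suffice for decay. A perfect fluid has no
friction, and sound cannot leave the star. For each harmonic there are thus
infinitely many acoustic frequencies, all embedded in the continuous spectrum of
the gravitational field. Decay fails if a single one of these modes leaves the
exterior unperturbed. Unique continuation from the exterior does not exclude
this, because the displacement of the surface remains free when the exterior
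field vanishes.

Our argument is global in the parameters. If uncountably many central densities
carry a non-radiating mode, then so do all of them, along an analytic branch. We
show that this branch has a Newtonian limit. If this happens for uncountably
many $n$, we obtain a second branch, of Lane--Emden stars, and follow it to
$n=0$. Along the second branch two moments of the density perturbation vanish.
At $n=0$ the first condition makes the mode a Jacobi polynomial. The second
moment is then a series whose terms have one sign, which is a contradiction. The
idea of following an embedded eigenvalue into a degenerate limit comes from the
theory of cusp forms; see Wolpert \cite{Wol} and Hillairet and Judge \cite{HJ}.

Our results are linear. They do not concern $l=0,1$, where there are no
gravitational waves. We do not determine the exceptional parameters, and we do
not claim that there are none.

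The plan is as follows. Section \ref{s:red} reduces the linearized equations to
a first order system, in the spirit of \cite{Mon}. Section \ref{s:res}
introduces the energy spaces and states the results. Section \ref{s:evol} solves
the initial value problem. Section \ref{s:spec} shows that non-radiating modes
are the only obstruction to decay, and Sections \ref{s:cont} and \ref{s:newt}
exclude them. Section \ref{s:rate} concerns the rate of decay. The Appendix
treats the dependence of the stars on the parameters.

\section{The Linearized Einstein--Euler System}\label{s:red}

\subsection{The static stars}

Put $w=\epsilon+p$, $c^2=dp/d\epsilon$ and $H=\int_0^p dp/w$. We allow any
equation of state of the form
\begin{equation}\label{eos}
 \epsilon=H^nf(H),\qquad n>1,\qquad d\epsilon/dH>0\ \text{ for }H>0,
\end{equation}
with $f$ positive and real analytic on $[0,\infty)$. For \eqref{poly} one has
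$\epsilon=K^{-n}(e^{H/(n+1)}-1)^n$. A static spherical solution has the metric
$-N^2dt^2+A^2dr^2+r^2d\Omega^2$, where
\begin{equation}\label{tov}
 B:=A^{-2}=1-\frac{2m}r,\qquad m'=r^2\epsilon,\qquad
 \eta:=\frac{rN'}N=\frac{m+r^3p}{rB},
\end{equation}
and $rH'=-\eta$ in the fluid. It is determined by the central value
$\sigma=H(0)>0$. We call it a \emph{star} if $H$ reaches zero at a finite radius
$R$. For $r\ge R$ we then have $m=M<R/2$ and $N^2=B$. With $d=R-r$, inside the
star
\[
 \epsilon\asymp w\asymp d^n,\qquad c^2\asymp d,\qquad
 -\epsilon'\asymp rd^{n-1}.
\]

Let $(0,\sigma_*)$ be the largest interval of this form on which the radius is
finite. If $n<5$, then $\sigma_*>0$ by Lemma \ref{l:app}. If $n<3$, all
solutions have finite radius \cite{RR}, so $\sigma_*=\infty$.

Fix a real normalized spherical harmonic $Y$ of degree $l\ge2$, and set
\[
\begin{gathered}
 L=l(l+1),\qquad j=\hL-1,\qquad W=NA,\\
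 \Lambda_0=3m-r^3\epsilon,\qquad \Lambda=jr+\Lambda_0,\qquad
 \Pi=\Lambda+r^3w .
\end{gathered}
\]
Since $\Lambda_0'=-r^3\epsilon'\ge0$, we have $\Lambda_0\ge0$ and
$\Lambda\asymp\Pi\asymp r$. The computations below use the following
consequences of \eqref{tov}:
\begin{gather}
 \frac{W'}W=\frac{rw}B,\qquad c^2\epsilon'=-\frac{w\eta}r,\qquad
 B\Big(1+\frac{rA'}A\Big)+\frac\Lambda r=B(1-\eta)+\frac\Pi r=\frac L2,
 \label{id1}\\
 rB\,\frac{(W\eta)'}W=2\eta-(1+2\eta)\frac{\Lambda_0}r .\label{id2}
\end{gather}

\subsection{The polar equations written as a first order system}

We use the Regge--Wheeler gauge \cite{RW,TC}. For $l\ge2$ it can always be
imposed and leaves no freedom, so all quantities below are gauge invariant. A
polar perturbation has the form
\[
 \delta g=\big(-2aN^2dt^2+2A\beta\,dt\,dr+2\alpha A^2dr^2
 +2\kappa r^2d\Omega^2\big)Y,\qquad \delta\epsilon=eY .
\]
The velocity of the fluid relative to the normal observers is the covector
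$Av_1Y\,dr+rv_2\,dY$. The second fundamental form of the slices is
$k_1A^2Ydr^2+k_2r^2Yd\Omega^2+2k_3rA\,dr\,dY$, with
\begin{equation}\label{kin}
 Nk_1=\frac{\beta'}A-\dot\alpha,\qquad Nk_2=\frac\beta{rA}-\dot\kappa,\qquad
 Nk_3=\frac\beta{2r}.
\end{equation}
The perturbations of $\log A$, $\log N$, $\epsilon$ and $H$ at fixed area radius
are
\[
 b=\alpha-\frac{(rA\kappa)'}A,\qquad \varphi=a-\eta\kappa,\qquad
 z=e-r\epsilon'\kappa,\qquad \psi=\frac{c^2z}w .
\]
The Hamiltonian and momentum constraints read
\begin{gather}
 (rBb)'+\hL(\kappa+\alpha)=r^2z,\label{ham}\\
 k_1=(rk_2)'+A\big(\hL k_3+rwv_1\big),\qquad
 \frac{(r^3k_3)'}{r^2A}-k_1-k_2=2rwv_2 .\label{mom}
\end{gather}
The evolution equation states that $\dot k$ is the linearization of
$-\nabla^2N+N(\mathrm{Ric}-(\epsilon-p)\bar g)$, where $\bar g$ is the metric of
the slice. Its trace free tangential part is $a=-\alpha$. With the help of
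\eqref{ham}, its tangential trace and its mixed part become
\begin{align}
 \frac{\dot k_2}N&=\frac{L(\kappa+a)}{2r^2}+\frac{B(1+2\eta)b}{r^2}
 -\frac{B\varphi'}r+w\psi,\label{ev2}\\
 \frac{rA\dot k_3}N&=-\varphi'
 +\frac1r\Big((1+\eta)b+(1-\eta)\varphi+\frac\kappa B\Big).\label{ev3}
\end{align}
The Euler equations in $r<R$ are
\begin{equation}\label{euler}
 A\dot v_1=-N(\psi+\varphi)',\qquad r\dot v_2=-N(\psi+\varphi).
\end{equation}
The continuity equation follows by differentiating \eqref{ham} in time.

We now take as unknowns $q=(Q,\kappa,z)$ and $P=(G,J,I)$, where
\begin{equation}\label{var}
\begin{aligned}
 Q&=rBb+\hL r\kappa,& G&=\frac{rN}\Pi\Big(\frac{k_3}A-k_2\Big),\\
 J&=r^2w\Big(\frac{Nv_1}A-rNk_2-\hL rG\Big),& I&=rw(Nv_2-rG).
\end{aligned}
\end{equation}
The functions $J$ and $I$ are a radial and a tangential current. Like $z$, they
vanish for $r>R$. The gravitational wave variable is $Z=rG$. We abbreviate
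\[
 S=\frac1\Pi\Big(jG-\frac J{rB}-2I\Big),\qquad
 \Xi=\frac{jr\kappa+\eta Q+r^3w\psi}\Pi .
\]
By \eqref{id1}, the constraint \eqref{ham} becomes
\begin{equation}\label{C}
 Q'+\frac L{2rB}(Q-\Lambda\kappa)=r^2z .
\end{equation}
Elimination of $k_1$ from \eqref{mom} gives
\begin{equation}\label{k3}
 Wk_3=r(G'+S)+(1-\eta)G,
\end{equation}
while \eqref{kin} gives
\begin{equation}\label{kin2}
 \dot\kappa=BWk_3+\Pi G/r,\qquad \dot b=-Nk_1+(rWk_2)'/A .
\end{equation}
It follows that
\begin{equation}\label{D}
\begin{aligned}
 \dot Q&=\hL\Lambda G-J,\\
 \dot\kappa&=rB(G'+S)+\hL G,\\
 r^2\dot z&=-J'+LI+\hL r^3(wS-\epsilon'G).
\end{aligned}
\end{equation}
We write this as $\dot q=DP$. The third line is obtained from the first two and
\eqref{C}. In particular, $DP$ satisfies \eqref{C} for every $P$.

Subtracting $r/B$ times \eqref{ev2} from \eqref{ev3} yields
\begin{equation}\label{Gdot}
 r^2\dot G=-N^2(\varphi+\Xi).
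\end{equation}
The relation $a=-\alpha$ means $\varphi=-b-(Wr\kappa)'/W$. When \eqref{Gdot},
\eqref{ev2} and \eqref{euler} are inserted into $\dot J$ and $\dot I$, the
function $\varphi$ cancels. We find
\begin{equation}\label{Dd}
\begin{aligned}
 \frac{r^2\dot G}{N^2}&=\frac{(Wr\kappa)'}W+b-\Xi,\qquad\qquad
 b=\frac1B\Big(\frac Qr-\frac L2\kappa\Big),\\
 \frac{\dot J}{r^2N^2Bw}&=-\frac{(W\psi)'}W+\frac{L(\eta\kappa+\Xi)}{2rB}
 -\frac{(1+2\eta)Q}{r^2B},\\
 \frac{\dot I}{N^2w}&=\Xi-\psi ,
\end{aligned}
\end{equation}
where the last two lines hold in $r<R$. We write this as $\dot P=-D^\dagger q$.

These steps can be reversed. Let $(q,P)$ solve \eqref{C}, \eqref{D} and
\eqref{Dd}. Define $\alpha=-a$ and $e$ from $q$, then $\beta=2rNk_3$ by the first
formula in \eqref{kin2}, and $v_1,v_2$ by \eqref{var}. Then \eqref{C} and
\eqref{D} give the constraints \eqref{ham} and \eqref{mom}.

Let $(k^*,v^*)$ be the values which the evolution equations prescribe for
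$(\dot k,\dot v)$. As $a=-\alpha$, the tensor $k^*$ has the same form as $k$. By
\eqref{ham} and the contracted Bianchi identity on the slice, $(k^*,v^*)$
satisfies \eqref{mom}. So does $(\dot k,\dot v)$. By \eqref{var} and \eqref{k3},
a solution of \eqref{mom} is determined by its triple $(G,J,I)$. Now \eqref{Dd}
says that the two triples agree. Hence $(\dot k,\dot v)=(k^*,v^*)$.

\begin{con}[The reduced polar system]\label{con:red}
The polar linearized Einstein--Euler equations are equivalent to
$\dot q=DP$, $\dot P=-D^\dagger q$, together with the constraint \eqref{C}.
\end{con}

Let $x$ be defined by $dx=(A/N)\,dr$ and $x(R)=0$. In $r>R$ the system implies
Zerilli's equation \cite{Zer},
\begin{equation}\label{zer}
 \ddot Z-Z_{xx}+VZ=0,\qquad
 V=B\,\frac{Lj^2r^3+6j^2Mr^2+18jM^2r+18M^3}{r^3(jr+3M)^2}.
\end{equation}

\subsection{The axial equations}

An axial perturbation has $\delta g=2(r^2\beta\,dt+rAh\,dr)\,{*dY}$ and velocity
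$rv\,{*dY}$, where $*$ is the Hodge operator of the sphere. Its second
fundamental form has a mixed component $k_4$ and a tangential component
$k_5=\beta/N$. In this case we put $Z=Nh$. The equations are
\begin{equation}\label{ax}
\begin{gathered}
 \frac{(r^3k_4)'}{r^2A}-jk_5=2rwv,\qquad \dot v=0,\\
 \dot k_4=\frac{jZ}{r^2},\qquad \dot k_5=\frac{(rZ)'}{r^2A},\qquad
 \dot h=-2Nk_4+\frac{r\beta'}A .
\end{gathered}
\end{equation}
They imply $\ddot Z-Z_{xx}+VZ=0$ for all $r>0$, now with
$V=N^2(L/r^2-6m/r^3+\epsilon-p)$.

\section{The Energy Spaces and the Principal Results}\label{s:res}

\begin{defn}[Polar energy spaces]
Let $\cP$ be the space of all $P$ for which
\[
 \|P\|^2=\int_0^\infty\frac AN\Big(\frac{Lj}2Z^2+\frac{J^2}{Br^2w}
 +\frac{LI^2}w\Big)dr
\]
is finite. Let $\cQ$ be the space of all $q$ which satisfy \eqref{C} and
\[
 |q|^2:=\int_0^\infty\big(\kappa^2+Q^2/r^2+r^2\psi z\big)\,dr<\infty .
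\]
On $\cQ$ we set
\begin{equation}\label{U}
 \|q\|^2=\int_0^\infty W\Big\{r^2\psi z+\frac1B\Big(\frac{Lj}2\kappa^2
 +L\eta\kappa\frac Qr-(1+2\eta)\frac{Q^2}{r^2}\Big)\Big\}dr .
\end{equation}
\end{defn}

The fluid terms are integrated over $r<R$. The next lemma is a relativistic form
of the Antonov--Lebovitz inequality.

\begin{lem}[The energy as a sum of squares]\label{l:pos}
Let $\vartheta=\eta/(1+\eta)$, $\Gamma=\Lambda_0+jr\vartheta$ and
$\zeta=\vartheta Q/\Gamma$. Then
\begin{equation}\label{sq}
 \|q\|^2=\int_0^\infty W\Big\{\frac{r^2c^2}w
 \Big(z+\frac{r\epsilon'Q}\Gamma\Big)^2
 +\frac{Lj}{2B}(\kappa-\zeta)^2+2j\zeta^2\Big\}dr ,
\end{equation}
and $\|q\|\asymp|q|$ on $\cQ$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:pos}]
Subtract $(W\eta Q^2/\Gamma)'$ from the integrand of \eqref{U}, and eliminate
$Q'$ by \eqref{C}. We claim that the result is the integrand of \eqref{sq}. The
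coefficients of $zQ$ and $\kappa Q$ agree because $c^2\epsilon'=-w\eta/r$ and
$\eta(\Lambda-\Gamma)=jr\vartheta$. For the coefficient of $Q^2$, we use
$\Gamma'=-r^3\epsilon'+j(r\vartheta)'$ and \eqref{id2}. The claim reduces to
\[
 B(1+\eta)(r\vartheta)'=(1+2B)\vartheta-\Lambda_0/r,
\]
which follows from \eqref{id2} and $B(1+\eta)=1-m/r+r^2p$. There are no boundary
terms. Indeed $\eta/\Gamma\asymp\vartheta/\Gamma\asymp1/r$, and $Q^2/r\to0$ at
both ends because $Q'$ and $Q/r$ are square integrable there.

The bound $\|q\|\le C|q|$ is clear from \eqref{U}. Conversely, \eqref{sq}
controls $\kappa$ and $Q/r$ in $L^2$. By \eqref{C}, it also controls
$Q'+r^3\epsilon'Q/\Gamma$ in $L^1(R/2,R)$. Since $\epsilon'$ is integrable, it
controls $\sup_{[R/2,R]}|Q|$. Now $c^2\epsilon'^2/w=\eta|\epsilon'|/r$ is
integrable, and $r\epsilon'/\Gamma=O(1/r)$ at the centre. Hence the first square
controls $\int r^2\psi z\,dr$.
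\end{proof}

The energy of a polar perturbation is $E=\frac12(\|q\|^2+\|P\|^2)$. That of an
axial one is
\[
 E=\frac L2\int_0^\infty W\Big(r^2k_4^2+\frac j2(r^2k_5^2+h^2)+r^2wv^2\Big)dr .
\]
Let $\cH$ be the Hilbert sum of these spaces of constrained data, over both
parities and an orthonormal basis of the harmonics with $l\ge2$. The
\emph{local energy} $E_{r_0}$ is obtained by integrating the nonnegative
densities over $r<r_0$, using \eqref{sq} for $\|q\|^2$.

We call a solution of the linearized equations \emph{regular} if it is a smooth
function of $t$ with values in $\cH$ and, for each harmonic, the coefficients of
$\delta g$ are smooth in $t$ with values in $H^1_{\rm loc}(0,\infty)$. The
Einstein equations must hold in the sense of distributions, also across $r=R$.
Since $\epsilon\in C^1$, the computations of Section \ref{s:red} are valid in
this class. A \emph{finite energy solution} is a limit of regular ones in
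$C(\mathbb R,\cH)$. No other boundary condition is imposed. In particular, $e$
may be of order $d^{n-1}$, which corresponds to a displacement of the surface.

The \emph{vorticity} is $d(e^Hu_\alpha dx^\alpha)$ restricted to the slices. It
is represented by $v$ in the axial case and by
\[
 \Omega=Av_1/N-(rv_2/N)'
\]
in the polar case. Data with zero vorticity are called \emph{irrotational}.

\begin{defn}[Non-radiating modes]
A non-radiating mode is a nonzero finite energy solution which belongs to one
harmonic, is harmonic in time with a frequency $\omega>0$, and vanishes for
$r>R$.
\end{defn}

\subsection{The principal results}

\begin{thm}[Asymptotic decomposition]\label{t:dec}
For every star with an equation of state \eqref{eos}, the following holds.
\begin{itemize}
\item[(i)] Each element of $\cH$ is the initial value of a unique finite energy
solution, and $E$ is conserved.
\item[(ii)] There is an orthogonal invariant decomposition
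$\cH=\cH_{\rm st}\oplus\cH_{\rm nr}\oplus\cH_{\rm rad}$. Here $\cH_{\rm st}$
consists of the stationary solutions, and its orthogonal complement consists of
the irrotational data. The space $\cH_{\rm nr}$ is the closed span of the
non-radiating modes.
\item[(iii)] For data in $\cH_{\rm rad}$, $E_{r_0}(t)\to0$ as $t\to\infty$ for
every $r_0$. Each harmonic and parity has a radiation field
$\mathcal F\in L^2(\mathbb R)$, such that
\[
 \int_0^\infty\Big|\sqrt{Lj/2}\,Z(t,x)-\mathcal F(t-x)\Big|^2dx\to0,
 \qquad E=\sum\int_{\mathbb R}\mathcal F^2 .
\]
Every square summable family of radiation fields occurs exactly once.
\end{itemize}
\end{thm}

The stationary solutions are the steady convective currents and differential
rotations described in \cite{LAF}. The next theorem is our main result.

\begin{thm}[Absence of non-radiating modes]\label{t:main}
There is a countable set $\mathcal E\subset(1,5)$ with the following property.
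If $n\in(1,5)\setminus\mathcal E$ and $f$ is any function as in \eqref{eos},
then $\cH_{\rm nr}=\{0\}$ for all but countably many $\sigma\in(0,\sigma_*)$.
\end{thm}

Since $\sigma_*=\infty$ for $n<3$, the two theorems give:

\begin{cor}[Linear asymptotic stability of polytropes]\label{cor:main}
Let $p=K\epsilon^\gamma$, with $\gamma\in(\frac43,2)$ outside a countable set.
For all but countably many central densities, every finite energy solution with
data in $\cH$ converges in local energy to the unique stationary solution with
the same vorticity. The difference of their energies equals the energy of the
radiation field. Irrotational solutions converge to zero.
\end{cor}

The decay is necessarily slow. Let $E^{(k)}$ be the sum of the energies of all
derivatives of order at most $k$ along the time translation and the rotations.

\begin{thm}[No rate faster than logarithmic]\label{t:rate}
Consider any star and any $k\ge0$. If $E_{2R}(t)\le\phi(t)E^{(k)}$ for all
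irrotational solutions, then $\limsup_{t\to\infty}(\log t)^{2k}\phi(t)>0$.
\end{thm}

Keir \cite{Kei} proved such a bound for scalar waves on ultracompact stars,
which trap light. Here sound is trapped, and the bound holds for all stars.

\section{The Initial Value Problem}\label{s:evol}

We fix the harmonic until Section \ref{s:rate}, and constants may depend on $l$.
Give $D$ its maximal domain $\{P\in\cP:DP\in\cQ\}$, with derivatives taken in
the sense of distributions on $(0,\infty)$. Then $D$ is closed.

\begin{lem}[The domain and the adjoint]\label{l:dom}
An element $P\in\cP$ lies in $\dom D$ if and only if
\begin{equation}\label{dom}
 Z',\ Z/r\in L^2(0,\infty),\qquad (J'-LI)/r\in L^2(d^{1-n}dr),\qquad J(R)=0 .
\end{equation}
The adjoint $D^*$ is $D^\dagger$ on its maximal domain.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:dom}]
The three lines of \eqref{D} give in turn the conditions on $Z/r$, $Z'$ and $J$.
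Near $R$, Hardy's inequality then gives
\begin{equation}\label{hardy}
 \int d^{-1-n}J^2dr\le\frac4{n^2}\int d^{1-n}J'^2dr<\infty .
\end{equation}
Let $\chi$ be a cutoff which vanishes near $0$ and near $\infty$, and replace
$P$ by $(\chi G,\chi J,\chi I+\chi'J/L)$. This multiplies $J'-LI$ by $\chi$, and
converges to $P$ in the graph norm as $\chi\to1$ with $r\chi'$ bounded. By
\eqref{hardy}, we may also cut off $J$ and $I$ near $R$. After mollification, we
see that $C_0^\infty(0,\infty)\times C_0^\infty(0,R)^2$ is a core.

For $P$ in this core, insert \eqref{D} into the polarization of \eqref{U} and
integrate by parts. The terms containing $S$ add up to $\hL\int W\Pi\,\Xi S\,dr$.
The coefficients of $J$ and $I$ are then those of
$\langle D^\dagger q,P\rangle$. For the coefficient of $G$ one uses in addition
\[
 \frac{(W\eta Q)'}W+r^3\epsilon'\psi
 -\frac L{2B}\Big(j\kappa+\frac{\eta Q}r\Big)
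 -\frac\Lambda{rB}\Big(\frac L2\eta\kappa-(1+2\eta)\frac Qr\Big)=jb,
\]
which follows from \eqref{C} and \eqref{id2}. Thus
$\langle q,DP\rangle=\langle D^\dagger q,P\rangle$.
\end{proof}

The kernel of $D$ has infinite dimension. The following lemma supplies the
compactness that we need.

\begin{lem}[A compact right inverse]\label{l:inv}
Let $r_0\ge R$. On the subspace of all $q\in\cQ$ which vanish for $r>r_0$, there
is a compact linear map $\cR$ into $\cP$ such that $D\cR q=q$, and $\cR q=0$ for
$r>r_0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:inv}]
Let $\chi$ be smooth, equal to $0$ near $0$ and to $1$ near $R$. Put
\[
 J=\chi\int_r^Rs^2z\,ds-(1-\chi)\int_0^rs^2z\,ds,\qquad
 G=\frac{2(Q+J)}{L\Lambda},
\]
and define $I$ by
\begin{equation}\label{Idef}
 \frac{L\Lambda}\Pi\,I=\chi'\int_0^Rs^2z\,ds+\frac L2r^3\epsilon'G
 -\frac{Lr^3w}{2\Pi}\Big(jG-\frac J{rB}\Big).
\end{equation}
Then $D(G,J,I)$ has the prescribed components $Q$ and $z$. By \eqref{C}, it also
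has the prescribed $\kappa$. For $\|q\|\le1$ we have
\begin{equation}\label{ptw}
 |Q|+|Z|\le Cr^{1/2},\qquad |J|\le Cr^{3/2}d^{n/2},\qquad |I|\le Cd^{n-1}.
\end{equation}
On $(0,r_0)$ these majorants have finite norm in $\cP$, because $n>1$. If $q$
tends weakly to zero, then $Z$, $J$ and $I$ tend to zero pointwise. Dominated
convergence gives compactness.
\end{proof}

Elements of bounded support are dense in $\cQ$: cut off $Q$ at large $r$ and
recompute $\kappa$ from \eqref{C}. So $D$ has dense range. The stationary polar
solutions are therefore the pairs $(0,P)$ with $P\in\ker D$.

\begin{lem}[Stationary solutions and vorticity]\label{l:vort}
The elements of $\ker D$ vanish for $r>R$, and $(\ker D)^\perp=\{\Omega=0\}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:vort}]
By \eqref{D}, $\tilde P\in\ker D$ means
\[
 \tilde J=\hL\Lambda\tilde G,\qquad
 2\tilde I=(W\Pi\tilde G)'/W-2r^2w\tilde G .
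\]
Thus $\tilde G=0$ for $r\ge R$, and
$\|\tilde P\|^2\asymp\int_0^R(r^2\tilde G'^2+\tilde G^2)d^{-n}dr$. The functions
$\tilde G\in C_0^\infty(0,R)$ are dense for this norm. From \eqref{var} and
\eqref{k3},
\begin{equation}\label{Om}
 \Omega=\frac1{N^2}\Big(\frac J{Br^2w}+r^2S\Big)-\Big(\frac I{N^2w}\Big)' .
\end{equation}
An integration by parts now gives
$\langle P,\tilde P\rangle=\hL\int W\Pi\tilde G\,\Omega\,dr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dec} (i)]
The operator $(q,P)\mapsto(DP,-D^*q)$ is skew-adjoint on $\cQ\times\cP$, so it
generates a group of isometries. By Conclusion \ref{con:red} and Lemma
\ref{l:dom}, every regular polar solution is an orbit of this group.

Conversely, consider an orbit which is smooth in $t$; such orbits are dense.
Then $Q,G,\kappa\in H^1_{\rm loc}$. Near $R$ we have $\psi\in L^2(d^{n-1}dr)$ and,
by \eqref{Dd}, $\psi'\in L^2(d^ndr)$. Hence $w\psi$, extended by zero, is in
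$H^1_{\rm loc}$. By \eqref{Gdot} and \eqref{kin2}, so are $a$, $\alpha$ and
$\beta$. The orbit is therefore a regular solution.

In the axial case, a stationary solution has $h=0$, $k_4=r\beta'/(2W)$ and
\[
 -\big(r^4\beta'/W\big)'+2jr^2(A/N)\beta=-4r^3Awv .
\]
For each $v$, the Lax--Milgram lemma gives exactly one solution of finite
energy. It is orthogonal to all data with zero velocity, because the scalar
product is a multiple of $\int(r^3\tilde k_4\beta)'dr=0$. After subtracting it,
we may assume $v=0$. Then \eqref{ax} again has the form $\dot q=DP$,
$\dot P=-D^*q$, with $q=(k_4,k_5)$, $P=Z$ and $\|P\|^2=\frac{Lj}2\int Z^2dx$.
Here $\dom D=H^1_0(0,\infty)$, and $D$ is injective with dense range. We conclude
as before.
\end{proof}

\section{Spectral Theory and Decay}\label{s:spec}

\begin{proof}[Proof of Theorem \ref{t:dec} (ii) and (iii)]
The assertions on $\cH_{\rm st}$ were proved in Section \ref{s:evol}. Since
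$E_{r_0}\le E$, dominated convergence reduces the others to one harmonic and one
parity. Let $\cA=D^*D$. The polar decomposition of $D$ identifies $q$
isometrically with an element $\hat q$ of $(\ker D)^\perp$, and
\begin{equation}\label{group}
 (P+i\hat q)(t)=e^{it\sqrt{\cA}}(P+i\hat q)(0).
\end{equation}

\emph{Step 1. Decoupling at the surface.}
Let $\cA^\circ$ be the operator of the form $\|DP\|^2$ restricted to the kernel
of the functional $\ell(P)=Z(R)$. The resolvents of $\cA$ and $\cA^\circ$ differ
by an operator of rank one, and
$\cA^\circ=\cA_{\rm int}\oplus\cA_{\rm ext}$.

In the polar case, an element $P\perp\ker D$ of the interior form domain is the
projection of $\cR DP$ onto $(\ker D)^\perp$. By Lemma \ref{l:inv}, the nonzero
spectrum of $\cA_{\rm int}$ is thus discrete. In the axial case this is clear.

The operator $\cA_{\rm ext}$ is $-\partial_x^2+V$ on $x>0$ with a Dirichlet
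condition, and $V$ is bounded and integrable. By the standard theory of Jost
solutions, its Weyl function $m_+$ extends continuously from the upper half
plane to $(0,\infty)$, with $\operatorname{Im}m_+>0$ there. In particular, its
spectrum in $(0,\infty)$ is absolutely continuous.

\emph{Step 2. The singular spectrum.}
Let $P_\xi=(\cA-\xi)^{-1}\ell$, where $\ell$ is regarded as an element of the
dual of the form domain. Put $F(\xi)=\ell(P_\xi)$. This is the Borel transform
of $(1+\lambda)^2d\mu(\lambda)$, where $\mu$ is the spectral measure of
$P_{-1}$. In $r>R$, the component $Z$ of $P_\xi$ is $F(\xi)$ times the Weyl
solution. Hence, for $\operatorname{Im}\xi>0$,
\[
 \operatorname{Im}F(\xi)=\operatorname{Im}\xi\,\|P_\xi\|^2
 \ge\tfrac{Lj}2|F(\xi)|^2\operatorname{Im}m_+(\xi).
\]
So $|F|\le C/\operatorname{Im}m_+$, and $\mu$ is absolutely continuous on
$(0,\infty)$.

Let $\cP_{\rm s}$ be the singular subspace of $\cA$ in $(0,\infty)$. For
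$P\in\cP_{\rm s}\cap\dom\cA$ we obtain
$\ell(P)=\langle(\cA+1)P,P_{-1}\rangle=0$, and therefore $\cA^\circ P=\cA P$.
Thus an element of $\cP_{\rm s}$ has the same spectral measure for $\cA$ and for
$\cA^\circ$. By Step 1, it vanishes for $r>R$ and its measure is discrete. So
$\cP_{\rm s}$ is spanned by eigenvectors supported in the star, and these give
the non-radiating modes. In the axial case there are none, by uniqueness for
ordinary differential equations. We define $\cH_{\rm rad}$ by the absolutely
continuous subspace of $\cA$. This proves (ii).

\emph{Step 3. The radiation field.}
Since $V\in L^1$, the resolvents of $\cA$ and of
$\cA_{\rm int}\oplus(-\partial_x^2)$ differ by a trace class operator. By the
Kuroda--Birman theorem and the invariance principle \cite[Section XI.3]{RS}, the
wave operators for their square roots exist and are complete. Hence, on
$\cH_{\rm rad}$, the orbit \eqref{group} is asymptotic in norm to a free
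Dirichlet half wave in $x>0$.

By the sine transform, such a half wave is asymptotic to $g(t-x)$. Here $g$ is
an arbitrary element of $L^2(\mathbb R)$ with positive frequencies, and
$\|g\|^2=2E$. The function $\mathcal F=\operatorname{Re}g$ has the required
properties. In particular, $P(t)\to0$ locally in $\cP$.

\emph{Step 4. The local energy.}
By density, we may assume that the data have compact spectral support in
$(0,\infty)$. Then $q=D\tilde P$, where $\tilde P=-\cA^{-1}\dot P$ also tends to
zero locally, by Step 3. Let $\chi\ge0$ be smooth, of bounded support, and equal
to $1$ for $r\le\max(R,r_0)$. We have
$D(\chi\tilde P)=\chi q+(0,rB\chi'\tilde G,0)$, with a similar formula in the
axial case. The density in \eqref{sq}, or its axial counterpart, integrated
against $\chi$ therefore equals
\[
 \langle D^*q,\chi\tilde P\rangle+O\big(\|q\|\,\|\chi'\tilde P\|\big).
\]
Both terms tend to zero.
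\end{proof}

\section{Continuation of Non-Radiating Modes}\label{s:cont}

\subsection{Two analytic families}

From now on all perturbations are polar. After changing the units of length and
time, we may assume that in the star
\begin{equation}\label{scale}
\begin{gathered}
 H=\sigma\theta,\qquad N=e^{-\sigma\theta},\qquad
 \epsilon=\sigma\hat\epsilon,\qquad p=\sigma^2\hat p,\qquad m=\sigma\hat m,\\
 \hat\epsilon=\theta^nf(\sigma\theta)/f(0),\qquad
 \hat w=\hat\epsilon+\sigma\hat p=d\hat p/d\theta .
\end{gathered}
\end{equation}
Then \eqref{tov} becomes
\begin{equation}\label{tov2}
 \hat m'=r^2\hat\epsilon,\qquad
 -\theta'=\frac{\hat m+\sigma r^3\hat p}{r^2(1-2\sigma\hat m/r)},\qquad
 \theta(0)=1 .
\end{equation}
At $\sigma=0$ this is the Lane--Emden equation $\Delta\theta=-\theta^n$. It does
not involve $f$, and its solution has a finite radius for $0<n<5$. We consider
two families, with a parameter $\tau$:
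\begin{itemize}
\item[(F1)] $n\in(1,5)$ and $f$ are fixed, and $\tau=\sigma\in[0,\sigma_*)$;
\item[(F2)] $\sigma=0$, and $\tau=n\in(0,5)$.
\end{itemize}

Let $\fa(P)$ be the integral \eqref{U} for $q=DP$, taken over $(0,R)$, and let
\begin{equation}\label{bform}
 \fb(P)=\int_0^R\frac AN\Big(\sigma\frac{Lj}2Z^2+\frac{J^2}{Br^2\hat w}
 +\frac{LI^2}{\hat w}\Big)dr .
\end{equation}
For $\sigma>0$, this is $\sigma$ times the interior part of $\|P\|^2$. Both
forms make sense at $\sigma=0$, because $c^2/w=d\theta/d\hat\epsilon$. Let
$\cV^+$ be the space of all $P$ on $(0,R)$ which satisfy \eqref{dom} and
$\fb(P)<\infty$. Let $\cV\subset\cV^+$ be the subspace $Z(R)=0$, which has
codimension one.

We call a pair $(\tau,\lambda)$ with $\lambda>0$ \emph{non-radiating} if there
is a nonzero $P\in\cV$ such that
\begin{equation}\label{nr}
 \fa(P,\tilde P)=\lambda\,\fb(P,\tilde P)\qquad\text{for all }\tilde P\in\cV^+ .
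\end{equation}
For $\sigma>0$, this says that $P$, extended by zero, is an eigenvector of
$\cA$. It thus gives a non-radiating mode with $\omega^2=\sigma\lambda$, and
conversely.

\begin{lem}[Analytic dependence]\label{l:fam}
In both families, $\cV\subset\cV^+$ can be identified with fixed Hilbert spaces
on which $\fa$ and $\fb$ are bounded and analytic in $\tau$. On $\cV$ we have
$\fa(P)\asymp|DP|^2$, the form $\fa+\fb$ is coercive, and $\fb(\cR DP)$ is a
compact form bounded by $C\fa(P)$. The constants are locally uniform in $\tau$,
including $\sigma=0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:fam}]
Use the coordinate $s\in[0,1]$ defined by $\theta=1-s^2$, and write
$J=\theta^{n/2}\bar J$, $I=\theta^{n/2}\bar I/r_s$. Then
\[
 r_s(J'-LI)=\theta^{n/2}\big(\bar J_s-L\bar I-ns\bar J/\theta\big).
\]
By \eqref{hardy} and Lemma \ref{l:app}, $\cV^+$ is the space of all
$(Z,\bar J,\bar I)$ such that
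\[
 Z_s,\quad Z/s,\quad \bar J/(s\theta^{1/2}),\quad \bar I,\quad
 \theta^{1/2}(\bar J_s-L\bar I)/s
\]
lie in $L^2(0,1)$. Both forms are integrals of quadratic expressions in these
five functions. By Lemma \ref{l:app}, their coefficients are analytic in $\tau$
with values in $C[0,1]$.

The quotients $\eta/\Gamma$, $\vartheta/\Gamma$ and $\epsilon'/\Gamma$ extend to
$\sigma=0$, since a factor $\sigma$ cancels. The pointwise identity behind
\eqref{sq} persists in the limit. There is no boundary term at $R$, because
$Q(R)=0$ for $P\in\cV$. The proof of $\|q\|\asymp|q|$ used only the
integrability of $\epsilon'$ at the surface, so it applies to all $n>0$.
Coercivity now follows from \eqref{D}, as in Lemma \ref{l:dom}.

The bounds \eqref{ptw} are locally uniform in (F1). In (F2) the last two terms
of \eqref{Idef} are absent. Then $I$ is bounded and supported away from $R$, so
the condition $n>1$ is not needed.
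\end{proof}

If $P\in\cV$ is $\fb$-orthogonal to $\ker D$, then $\fb(P,P-\cR DP)=0$, and so
\begin{equation}\label{gap}
 \fb(P)\le\fb(\cR DP)\le C\fa(P).
\end{equation}
Hence the positive eigenvalues of $\fa$ relative to $\fb$ on $\cV$ are isolated
and have finite multiplicity. They satisfy $\lambda\ge1/C$, locally uniformly in
$\tau$.

\begin{lem}[An alternative]\label{l:alt}
Consider (F1) on $(0,\sigma_*)$, or (F2) on $(0,5)$. Either there are only
countably many non-radiating pairs, or there is an analytic function
$\lambda(\tau)$ on the whole interval such that every pair
$(\tau,\lambda(\tau))$ is non-radiating. In the second case, except at isolated
values of $\tau$, every solution of \eqref{nr} with $\fb(P)=1$ satisfies
\begin{equation}\label{HF}
 \frac{d\lambda}{d\tau}=(\partial_\tau\fa)(P)-\lambda\,(\partial_\tau\fb)(P).
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:alt}]
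Regard the forms as bounded operators on $\cV$. Then
$(\fa+\fb)^{-1/2}\fb\,(\fa+\fb)^{-1/2}$ is an analytic self-adjoint family, with
eigenvalues $1/(1+\lambda)$. Let $\lambda_0>0$ be an eigenvalue at $\tau_0$. By
Rellich's theorem \cite[Chapter VII]{Kat}, the spectrum near
$(\tau_0,\lambda_0)$ consists of finitely many analytic branches, with analytic
bases of eigenvectors. Distinct branches are disjoint for $\tau\ne\tau_0$, and
\eqref{HF} holds on each of them.

For an eigenvector, \eqref{nr} is one further linear condition, whose
coefficients are analytic in $\tau$. A branch of multiplicity at least two is
therefore non-radiating throughout. A simple branch is non-radiating either
throughout or nowhere in a punctured neighbourhood of $\tau_0$. So either all
non-radiating pairs are isolated, and hence countable, or they contain an
analytic arc.

On such an arc, \eqref{HF} and \eqref{gap} give
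$|d\lambda/d\tau|\le C\lambda$, with $C$ locally uniform in the open interval.
If the arc ended at an interior point, $\lambda$ would have a finite positive
limit there. This limit is an eigenvalue, and the local description continues
the arc beyond that point.
\end{proof}

\subsection{The Newtonian limit}

At $\sigma=0$ the form $\fb$ loses its first term, and a branch of eigenvalues
may escape to infinity. We show that a non-radiating branch does not.

\begin{prop}[Reduction to Lane--Emden stars]\label{p:lim}
If (F1) has uncountably many non-radiating pairs, then it has one with
$\sigma=0$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:lim}]
Take $\lambda(\sigma)$ from Lemma \ref{l:alt}, and solutions $P$ of \eqref{nr}
with $\fb(P)=1$. Fix $\sigma_1<\sigma_*$. For $0<\sigma\le\sigma_1$, formulas
\eqref{HF}, \eqref{bform} and \eqref{gap} give
\begin{equation}\label{HF2}
 -\frac{d\log\lambda}{d\sigma}\le C+\frac{Lj}2\int_0^R\frac AN Z^2dr .
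\end{equation}

\emph{Step 1. The frequency is bounded.}
As $\fb(P)=1$, the last term in \eqref{HF2} is at most $1/\sigma$. Integration
from $\sigma$ to $\sigma_1$ shows that $\omega^2=\sigma\lambda\le C$.

\emph{Step 2. The eigenvalue $\lambda$ is bounded.}
Let $q=DP$. The equation $D^\dagger q=\omega^2P$ holds on $(0,\infty)$, and both
$P$ and $q$ vanish for $r>R$. Hence $G(R)=\kappa(R)=J(R)=0$, and
\[
 rBG'=\kappa-\hL G-rBS,\qquad
 \frac{(Wr\kappa)'}W=-\frac{\omega^2r^2G}{N^2}-b+\Xi .
\]
Express $Q$ and $z$ through \eqref{D}. The only derivative on the right hand
sides is then the term $-rc^2J'/\Pi$ in $\Xi$. It disappears if we use
$\hat\kappa=\kappa+c^2J/\Pi$ in place of $\kappa$. Since $Wrc^2/\Pi$ is bounded
in $C^1[0,R]$, Step 1 gives
\[
 r|G'|+r|\hat\kappa'|\le C\big(|G|+|\hat\kappa|+|J|/r+|I|\big).
\]
The functions $J/r$ and $I$ are bounded in $L^2$. Gronwall's inequality, started
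at $R$, yields $|G|\le Cr^{-\nu}$, with $C$ and $\nu>0$ independent of $\sigma$.

On the other hand, coercivity gives $\int G^2dr\le C(1+\lambda)\le C/\sigma$.
Splitting the integral at $r=\delta=\sigma^{1/(2+2\nu)}$, we obtain
\[
 \int_0^RZ^2dr\le C\delta^2/\sigma+C\delta^{-2\nu}\le C\sigma^{-\nu/(1+\nu)} .
\]
This is integrable at $\sigma=0$, so \eqref{HF2} shows that $\lambda$ is
bounded.

\emph{Step 3. Passage to the limit.}
Now $P$ is bounded in $\cV$. Along a sequence $\sigma\to0$, we have
$\lambda\to\lambda_0>0$ and $P\rightharpoonup P_0$. The forms converge in norm,
so $P_0$ satisfies \eqref{nr} at $\sigma=0$. If $P_0$ were zero, $\cR DP$ would
tend to zero pointwise. Then \eqref{ptw} would give $\fb(\cR DP)\to0$, contrary
to \eqref{gap} and $\fb(P)=1$.
\end{proof}

\section{Non-Radiating Modes of Lane--Emden Stars}\label{s:newt}

In this section $\sigma=0$ and $\rho=\theta^n\le1$. We identify a function
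$u(r)$ with $u(r)Y$. Thus
$\nabla u\cdot\nabla\tilde u=u'\tilde u'+Lu\tilde u/r^2$ and
$\Delta u=(r^2u')'/r^2-Lu/r^2$. An integral without a stated measure is taken
over $(0,R)$ with respect to $r^2dr$.

Let $(n,\lambda)$ be non-radiating, and let $q=DP$. At $\sigma=0$ we have
$N=W=B=1$, $\eta=0$, $\Lambda=\Pi=jr$ and $\Xi=\kappa$. By the computation in
Lemma \ref{l:dom}, \eqref{nr} reads
\[
 Q=\hL r\kappa-r^2\kappa',\qquad \lambda J=r^2\rho(\psi-\kappa)',\qquad
 \lambda I=\rho(\psi-\kappa),\qquad \kappa(R)=0 .
\]
Moreover $Q(R)=0$. Put $y=-\kappa$ and $u=(\psi+y)/\lambda$. These are the
perturbed Newtonian potential and the potential of the displacement. Together
with \eqref{C} and \eqref{D}, the equations become
\begin{equation}\label{newt}
\begin{gathered}
 \Delta y=z=n\theta^{n-1}\psi=-\operatorname{div}(\rho\nabla u),\qquad
 \psi=\lambda u-y,\\
 J=r^2\rho u',\qquad y(R)=y'(R)=J(R)=0 .
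\end{gathered}
\end{equation}
We normalize by $\fb(P)=\int\rho|\nabla u|^2=1$. Since
$\int|\nabla y|^2=-\int zy=-\int\rho\nabla u\cdot\nabla y$, we have
\begin{equation}\label{en}
 \int|\nabla y|^2\le1,\qquad
 \int\theta^{1-n}z^2=n\int z\psi\le n(\lambda+1).
\end{equation}

\begin{lem}[Two vanishing moments]\label{l:mom}
Let $F(0)=0$ and
\begin{equation}\label{F}
 F'(r)=\frac1r\int_0^r\Big[\Big(\frac sr\Big)^3-\Big(\frac sr\Big)^{2l+1}\Big]
 \theta^{n-1}(s)\,\theta'(s)\,ds .
\end{equation}
Then $\int\rho\nabla u\cdot\nabla r^l=0$ and
$\int\rho\nabla u\cdot\nabla(r^lF)=0$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:mom}]
The function $h=r^l$ is harmonic, and $y$ has zero Cauchy data at $R$. So
$\int zh=\int h\Delta y=0$, which is the first identity. Multiply it by
$\lambda$ and use $\rho'\psi=\theta'z$. This gives
\[
 0=\int\rho\nabla(\psi+y)\cdot\nabla h=-\int z\theta'h'-\int y\rho'h' .
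\]
There is no boundary term, since $\rho\psi/d$ is integrable.

Let $F_1'=r^{-2l-2}\int_0^rs^{2l+1}\rho'ds$. Then $\Delta(lr^lF_1)=\rho'h'$, and
so $\int y\rho'h'=l\int zr^lF_1$. Therefore $\int zr^l(-\theta'/r-F_1)=0$. By
the Lane--Emden equation, $(-\theta'/r)'=r^{-4}\int_0^rs^3\rho'ds$. Hence
$-\theta'/r-F_1$ differs from $nF$ by a constant, and the second identity
follows.
\end{proof}

\begin{lem}[No escape as $n\to0$]\label{l:esc}
Suppose that $\lambda(n)$ is continuous on $(0,1]$ and that every pair
$(n,\lambda(n))$ is non-radiating. Then $n\lambda(n)$ is bounded.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:esc}]
Let $\cC$ be the self-adjoint operator in $L^2(n\theta^{n-1}r^2dr)$ which
belongs to the form $\int\rho|\nabla u|^2$ on its maximal domain. For $\tilde u$
in this domain, $J\tilde u/(rd)$ is integrable with respect to $dr$, by
\eqref{hardy}. So integration by parts produces no boundary terms, and
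$\cC u=\lambda u-y$. By \eqref{en},
\[
 \|(\cC-\lambda)\cC^{1/2}u\|^2=\int\rho|\nabla y|^2\le1=\|\cC^{1/2}u\|^2 .
\]
Thus $n\lambda$ lies within distance $1$ of the spectrum of $n\cC$.

To locate this spectrum, let $x=\int_0^r\theta^{-1/2}dr\in(0,X)$, and multiply
the unknown by $r\theta^\mu$, where $\mu=(2n-1)/4$. This Liouville
transformation takes $n\cC$ to $-\partial_x^2+\mathcal U$, with
\begin{align*}
 \mathcal U&=\frac{L\theta}{r^2}+\mu\big(\mu-\tfrac12\big)\frac{\theta'^2}\theta
 +\mu\theta''+\big(2\mu+\tfrac12\big)\frac{\theta'}r\\
 &=\frac{L\,\varkappa^2}{\sin^2\varkappa x}
 +\frac{\big((n-1)^2-\frac14\big)\varkappa^2}{\cos^2\varkappa x}+O(1),
 \qquad \varkappa=\frac\pi{2X}.
\end{align*}
We have used $\theta/r^2=x^{-2}+O(1)$ and $\theta'^2/\theta=4(X-x)^{-2}+O(1)$.
By Lemma \ref{l:app}, these bounds are uniform for $0<n\le1$, and
$\varkappa\asymp1$.

Without the bounded term, the differential operator has the complete orthogonal
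system of eigenfunctions
\[
 \sin^{l+1}(\varkappa x)\,\cos^{n-\frac12}(\varkappa x)\,
 P_k^{(l+\frac12,\,n-1)}(\cos2\varkappa x),\qquad k\ge0,
\]
with eigenvalues $\varkappa^2(2k+l+n+\frac12)^2$. Here the $P_k$ are Jacobi
polynomials. After division by $r\theta^\mu$, these functions are Lipschitz in
$r$ and $O(r^l)$ at the centre. They therefore belong to $\dom\cC$.

It follows that $n\lambda$ lies within a fixed distance of one of these
eigenvalues. For all large $k$, it thus differs from
$\varkappa^2(2k+l+n+\frac32)^2$ for every $n\in(0,1]$. Choose such a $k$ for
which $n\lambda$ is the smaller of the two at $n=1$. By continuity, it remains
the smaller.
\end{proof}

\begin{prop}[The Newtonian exceptional set]\label{p:newt}
The family (F2) has only countably many non-radiating pairs.
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:newt}]
Suppose not. By Lemmas \ref{l:alt} and \ref{l:esc}, there are normalized
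solutions of \eqref{newt} with $n\to0$ and $n\lambda\to\lambda_*<\infty$. By
Lemma \ref{l:app}, $R\to\sqrt6$ and $\theta\to\theta_0=1-r^2/6$.

\emph{Step 1. The limiting mode.}
The function $u$ solves $\theta\Delta u+n\theta'u'+n\lambda u=ny$. By interior
elliptic estimates, a subsequence converges in $H^1_{\rm loc}$ of the open ball
to a solution $u_0$ of
\[
 \theta_0\Delta u_0+\lambda_*u_0=0 .
\]
Near the surface, $J'=L\rho u-r^2z$ is bounded in $L^2(d\,dr)$, by \eqref{en}.
Hence $J^2\le C(1+|\log d|)$, and $\rho u'^2\le Cd^{-n}(1+|\log d|)$. So
$\rho|\nabla u|^2$ is uniformly integrable, and $\int|\nabla u_0|^2=1$.

\emph{Step 2. The limiting moments.}
The bracket in \eqref{F} is at most $C(1-s/r)\le C\theta(s)$. Hence $F'$ is
uniformly bounded, and it converges pointwise to the function $F_0'$ obtained by
setting $n=0$. Put $\xi=r^2/6$. Expanding $1/\theta_0$ in a geometric series, we
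find
\[
 \frac{dF_0}{d\xi}=-\sum_{i\ge0}c_i\xi^i,\qquad
 c_i=\frac1{2i+5}-\frac1{2i+2l+3}.
\]
The $c_i$ are summable, and they are positive because $l\ge2$.

Write $u_0=r^l\Phi(\xi)$. For a Lipschitz function $g$,
\[
 \int\nabla u_0\cdot\nabla(r^lg)=\int_0^{\sqrt6}r^{2l+2}\,\partial_r\Phi\,
 \partial_rg\,dr+\big[lr^{2l+1}\Phi g\big]_{r=\sqrt6}.
\]
Passing to the limit in Lemma \ref{l:mom}, we obtain from $g=1$ and $g=F_0$
\begin{equation}\label{two}
 \Phi(1)=0,\qquad \sum_{i\ge0}c_i\int_0^1\xi^{l+\frac32+i}\,\Phi'(\xi)\,d\xi=0 .
\end{equation}

\emph{Step 3. The contradiction.}
The equation for $u_0$ reads
\begin{equation}\label{jac}
 -(1-\xi)\big(\xi\Phi''+(l+\tfrac32)\Phi'\big)=\tfrac32\lambda_*\Phi .
\end{equation}
On the polynomials which vanish at $\xi=1$, the operator on the left is
triangular, with distinct diagonal entries $k(k+l+\frac12)$. So it has a
polynomial eigenfunction $\Phi_k$ of each degree $k\ge1$.

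Eigenfunctions which vanish at $1$ and have different eigenvalues are orthogonal
for the product $\int_0^1\xi^{l+3/2}\Phi'\tilde\Phi'd\xi$, provided their norms
are finite. Thus the $\Phi_k'$ are the orthogonal polynomials for the weight
$\xi^{l+3/2}$ on $(0,1)$. These are complete, so $\Phi$ is a nonzero multiple of
one $\Phi_k$. By Rodrigues' formula,
\[
 \xi^{l+\frac32}\Phi'=C\,\frac{d^{k-1}}{d\xi^{k-1}}
 \Big(\xi^{l+k+\frac12}(1-\xi)^{k-1}\Big),\qquad C\ne0 .
\]
Integrate by parts $k-1$ times in \eqref{two}. The integrals vanish for
$i<k-1$. For $i\ge k-1$ they are nonzero and all have the same sign. Their sum
with the weights $c_i>0$ cannot vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathcal E$ be the set of all $n\in(1,5)$ which occur in a non-radiating
pair of (F2) for some $l\ge2$. It is countable by Proposition \ref{p:newt}, and
it does not depend on $f$. Let $n\notin\mathcal E$. By Proposition \ref{p:lim},
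for each $l$ only countably many $\sigma$ admit a polar non-radiating mode.
There are no axial ones. The union over $l$ is countable.
\end{proof}

\section{The Rate of Decay}\label{s:rate}

\begin{proof}[Proof of Theorem \ref{t:rate}]
In this proof the constants are independent of $l$. Restrict the form $\|DP\|^2$
to those $P$ which vanish for $r\ge2R$. By Lemma \ref{l:inv}, it has a lowest
positive eigenvalue $\omega_l^2$. We claim that $\omega_l^2=o(L)$ as
$l\to\infty$.

Given $\delta>0$, take a nonzero $\chi\in C_0^\infty(0,R)$ supported where
$N^2c^2/r^2\le\delta$. Put $G=0$ and $I=N^2w\chi$, and determine $J$ from
\eqref{Om} and $\Omega=0$. Then $J$ is bounded in $C^1$, and $P\perp\ker D$ by
Lemma \ref{l:vort}. The components of $DP$ satisfy $Q=O(1)$, $\kappa=O(1/L)$ and
$r^2z=LI+O(1)$. Hence
\[
 \|DP\|^2=L^2\int\frac{Wc^2I^2}{r^2w}\,dr+O(L),\qquad
 \|P\|^2=L\int\frac{WI^2}{N^2w}\,dr+O(1).
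\]
So $\omega_l^2\le\delta L+O(1)$, which proves the claim.

By \eqref{zer}, $V=BL/r^2+O(1)$ on $[R,2R]$. Thus $V-\omega_l^2\ge L/C$ there
for large $l$. Take a normalized eigenvector. Since $Z(2R)=0$, Sturm's
comparison with a hyperbolic sine shows that $Z$ is exponentially small in $l$
on $[3R/2,2R]$. By the equation, so is $Z_x$. Cutting off in this interval, we
obtain a unit vector $\tilde P\in\dom\cA$. It is irrotational, is supported in
$r\le2R$, and satisfies
\[
 \|(\cA-\omega_l^2)\tilde P\|\le e^{-8c_0l}
\]
for some $c_0>0$.

Let $P^\sharp$ be the spectral projection of $\tilde P$ to
$|\cA-\omega_l^2|\le e^{-4c_0l}$. Then
$\|P^\sharp-\tilde P\|\le e^{-4c_0l}$. The solution with data $(0,P^\sharp)$ is
irrotational and has $E^{(k)}\le Cl^{2k}E$. For $t\ge1$ it satisfies
\[
 P(t)=\cos(t\sqrt{\cA})P^\sharp=\cos(\omega_lt)\tilde P+O(te^{-2c_0l}).
\]
There is a time $t_l\in[e^{c_0l},4e^{c_0l}]$ with
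$|\cos\omega_lt_l|\ge\frac12$. For large $l$ we then have
$E_{2R}(t_l)\ge E/5$. Hence $\phi(t_l)\ge C^{-1}(\log t_l)^{-2k}$.
\end{proof}

\appendix
\section{Dependence of the Stars on the Parameters}

\begin{lem}[The rescaled stars]\label{l:app}
Let $\theta=1-s^2$ in \eqref{tov2}.
\begin{itemize}
\item[(a)] If $1<n<5$, then $\sigma_*>0$. In both families, $r/s$, $r_s$ and
$\hat m/r^3$ are positive, and analytic in $\tau$ with values in $C[0,1]$.
\item[(b)] For $\sigma=0$ and $0<n\le1$, the functions $\theta''$ and
$\theta'/r$ are uniformly bounded, and $\theta\asymp d$ uniformly. As $n\to0$,
we have $R\to\sqrt6$ and $\theta\to1-r^2/6$ in $C^1[0,\sqrt6]$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:app}]
(a) Take $\xi=s^2$ as independent variable, and $U_1=r^2/\xi$,
$U_2=\hat m/r^3$ as unknowns. With $B=1-2\sigma\xi U_1U_2$, the system
\eqref{tov2} becomes
\[
 \xi\frac{dU_1}{d\xi}=-U_1+\frac{2B}{U_2+\sigma\hat p},\qquad
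 \xi\frac{dU_2}{d\xi}=\frac{(\hat\epsilon-3U_2)B}{U_1(U_2+\sigma\hat p)} .
\]
Near $\xi=0$ the right hand side is holomorphic in all variables and parameters.
At its positive zero for $\xi=0$, the linearization has the eigenvalues $-1$ and
$-\frac32$. Neither is a positive integer. By the Briot--Bouquet theorem, the
regular solution is therefore holomorphic in $(\xi,\sigma,n)$ for small $\xi$.

On $[\xi_0,1]$, $\xi_0>0$, the system is regular. It is continuous in $\xi$, and
holomorphic in the unknowns and the parameters for $\operatorname{Re}n>0$. The
radius is finite exactly when the solution exists up to $\xi=1$ with $U_1$,
$U_2$ and $B$ positive. This is an open condition, and it holds at $\sigma=0$
for $n<5$. Where it holds, the solution is holomorphic in the parameters with
values in $C[0,1]$. Finally,
\[
 r=s\sqrt{U_1},\qquad r_s=\frac{2B}{\sqrt{U_1}\,(U_2+\sigma\hat p)} .
\]

(b) From $0\le\theta^n\le1$ we get $0\le-\theta'\le r/3$, $|\theta''|\le1$ and
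$\theta\ge1-r^2/6$. Hence $\theta^n\to1$ on $[0,\sqrt6)$, which gives the
convergence of $\theta$. The function $-r^2\theta'$ is increasing, and it is
bounded below at $r=1$ uniformly in $n$. Together with (a), this gives
$R\to\sqrt6$ and $\theta\asymp d$.
\end{proof}

\end{document}
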